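\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bD}{\mathbf D}
\newcommand{\sD}{\mathsf D}
\newcommand{\sC}{\mathsf C}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\tu}{\widetilde u}
\newcommand{\hz}{\mathring h}
\newcommand{\Riem}{\mathrm{Riem}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\bf\Large Global stability of Minkowski spacetime for the Einstein--Standard Model equations with uniform energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
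\maketitle

\begin{abstract}
We consider the Einstein equations coupled to the classical Standard Model with massive neutrinos, and more generally to Yang--Mills--Higgs--Dirac theories in which only the unbroken gauge fields are massless. We prove that small perturbations of Minkowski spacetime and the Higgs vacuum are future geodesically complete and decay. The data are either hyperboloidal, with no support condition, or Kerr--Newman outside a ball. In the foliation by proper time, the higher order energies of the neutral massive fields stay bounded. This applies in particular to the Einstein--Klein--Gordon equations.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model problem and main result}

We study gravity in dimension $1+3$ coupled to a gauge theory with a Higgs mechanism. The gauge group $G$ is compact and connected, and its Lie algebra $\mathfrak g$ carries an invariant inner product. The unknowns are:
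\begin{itemize}
\item a metric $g$ of signature $(-,+,+,+)$;
\item a $G$-connection $\bA$, with curvature $\bF$ and covariant derivative $\bD$;
\item a scalar field $\Phi$ with values in a real orthogonal representation;
\item commuting Weyl spinors $\psi=(\psi_L,\psi_R)$ of opposite chirality, with values in unitary representations $R_L,R_R$.
\end{itemize}
Fix a smooth invariant potential $U(\Phi)$ and an equivariant real-affine map $\Phi\mapsto y(\Phi)\in\mathrm{Hom}(R_R,R_L)$. Put $Y(\Phi)\psi=(y\psi_R,y^*\psi_L)$. With $\gamma^\mu\gamma^\nu+\gamma^\nu\gamma^\mu=-2g^{\mu\nu}$, the equations are
\begin{equation}\label{eq:model}
\begin{aligned}
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}&=T_{\mu\nu},\\
\langle \bD^\mu\bF_{\mu\nu},X\rangle&=\langle X\Phi,\bD_\nu\Phi\rangle-\Re\bar\psi\, i\gamma_\nu X\psi\qquad(X\in\mathfrak g),\\
\bD^\mu\bD_\mu\Phi&=\mathrm{grad}_\Phi\big(U+\Re\bar\psi Y\psi\big),\\
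i\gamma^\mu\bD_\mu\psi&=Y(\Phi)\psi,
\end{aligned}
\end{equation}
where
\[
T_{\mu\nu}=\langle\bF_{\mu\lambda},\bF_\nu{}^\lambda\rangle+\langle\bD_\mu\Phi,\bD_\nu\Phi\rangle
-g_{\mu\nu}\big(\tfrac14\langle\bF_{\alpha\beta},\bF^{\alpha\beta}\rangle+\tfrac12\langle\bD_\alpha\Phi,\bD^\alpha\Phi\rangle+U\big)-\Re\bar\psi\, i\gamma_{(\mu}\bD_{\nu)}\psi .
\]
We perturb Minkowski spacetime with a constant field $\Phi_0$, under two assumptions.
\begin{itemize}
\item[(A1)] $U(\Phi_0)=0$, $dU(\Phi_0)=0$, and the Hessian $U''$ at $\Phi_0$ is positive definite on $\mathcal N=(\mathfrak g\Phi_0)^\perp$.
\item[(A2)] $y_0=y(\Phi_0)$ is invertible, or there are no spinors.
\end{itemize}
Let $H$ be the identity component of the stabilizer of $\Phi_0$, and write $\mathfrak g=\fh\oplus\mathfrak m$ orthogonally. In the Standard Model $G=SU(3)\times SU(2)\times U(1)$ and $\fh=\mathfrak{su}(3)\oplus\mathfrak u(1)$. There (A2) says that all quarks and leptons have nonzero Dirac masses. The choice $\Phi_0=0$ gives the Einstein--Klein--Gordon equations, and the Einstein--Maxwell and Einstein--Yang--Mills equations with massive charged scalars and spinors.

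We work in the unitary gauge $\Phi=\Phi_0+\varphi$, $\varphi\in\mathcal N$. It exists on any contractible region where $\Phi$ is close to the orbit of $\Phi_0$. Split $\bA=A+W$ into its $\fh$ and $\mathfrak m$ parts. Let $F$ be the curvature of $A$, and let $D$ be the Levi-Civita connection coupled to $A$. The massive fields are collected in
\[
V=(B,P,\varphi,\psi,\Psi),\qquad B=\bF_{\mathfrak m},\quad P=\bD\Phi,\quad\Psi=\bD\psi .
\]
We write $V_{\rm neu}$ for the component of $V$ annihilated by $\fh$. In the Standard Model it contains the Higgs boson, the $Z$ boson and the neutrinos.

Data are prescribed on hyperbolic space $(\HH,\hz)$. They consist of a metric $h$, a second fundamental form $k$ and the matter fields, subject to the Einstein and Gauss constraints. The unit hyperboloid in Minkowski spacetime has $h=k=\hz$. Fix $o\in\HH$ and set
\[
\omega=\big(\cosh\mathrm{dist}(o,\cdot)\big)^{3/4}.
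\]
Let $s-1$ be the proper time along the geodesics normal to the initial slice, and let $\Sigma_s$ be its level sets. In Minkowski spacetime $s=\sqrt{t^2-|x|^2}$. Tensors and spinors are measured in orthonormal frames adapted to $\Sigma_s$, and all Sobolev norms are gauge covariant. With $\bar D$ the Levi-Civita connection of $\Sigma_s$ coupled to $A$, define
\[
\mathcal E_n(s,V)=\sum_{l\le n}\int_{\Sigma_s}|(s\bar D)^lV|^2\,d\mu .
\]
The operators $s\bar D$ are the Lorentz boosts of the local rest frame.

\begin{theorem}\label{thm:1}
Assume (A1) and (A2), and fix an integer $n_0\ge2$ and $\delta_0>0$. There are $N$ and $\eps_0>0$ such that the following holds for $\eps\le\eps_0$. Let smooth data on $\HH$ satisfy the constraints and
\begin{equation}\label{eq:data}
\|h-\hz\|_{H^{N+2}}+\|k-h\|_{H^{N+2}}+\|\omega V\|_{H^{N+2}}+\|\omega F\|_{H^{N+2}}\le\eps .
\end{equation}
Their future development is $[1,\infty)\times\HH$ with $g=-ds^2+s^2h_s$, and it is future causally geodesically complete. There is a hyperbolic metric $h_\infty$ such that
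\begin{equation}\label{eq:decay}
\omega|V|\lesssim\eps s^{-3/2},\quad \omega|F|\lesssim\eps s^{-2},\quad|\Riem|\lesssim\eps s^{-3+\delta_0},\quad|h_s-h_\infty|\lesssim\eps s^{-1+\delta_0}.
\end{equation}
The energies satisfy
\begin{equation}\label{eq:energy}
\mathcal E_0(s,V)+\mathcal E_{n_0}(s,V_{\rm neu})\lesssim\eps^2,\qquad \mathcal E_{n_0}(s,V)\lesssim\eps^2s^{\delta_0}.
\end{equation}
In the gauge $A(\del_s)=0$ and in a frame parallel along $\del_s$, there are profiles $V_1,V_2$ on $\HH$ with
\begin{equation}\label{eq:scatter}
s^{3/2}V=\cos(sM)V_1+\sin(sM)V_2+O(\eps s^{-1/2+\delta_0}),
\end{equation}
where $M$ is the mass matrix in \eqref{eq:KG}.
\end{theorem}

The first two rates in \eqref{eq:decay} are those of a free Klein--Gordon field and of a Coulomb field along timelike rays. The next theorem treats asymptotically flat data. Its radius $1/2$ is a normalization, since rescaling preserves (A1) and (A2).

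\begin{theorem}\label{thm:2}
Let smooth data on $\mathbb R^3$ satisfy the constraints and be $\eps$-close to the vacuum in $C^{N+10}(\{|x|\le1\})$. Suppose that for $|x|\ge1/2$ they are induced on $\{t=0\}$ by a Kerr--Newman solution in outgoing Kerr--Schild coordinates, with $\Phi=\Phi_0$ and $\psi=0$. Let its mass $m$, charge $q\in\fh$ and rotation parameter $a$ satisfy $|m|+|q|\le\eps$ and $|a|\le1/4$. If $\eps$ is small, the development is future causally geodesically complete. It contains a hyperboloidal slice to which Theorem \ref{thm:1} applies.
\end{theorem}

\subsection{Brief history and motivation}

Minkowski spacetime was proved stable in vacuum by Christodoulou and Klainerman \cite{CK}, and in wave coordinates by Lindblad and Rodnianski \cite{LR}. For massless matter, see Friedrich \cite{Fr2} on hyperboloidal data for Yang--Mills fields, Kauffman and Lindblad \cite{KL} on charged scalars, and Chen \cite{Chen} on spinors. Massive matter is not compatible with the scaling and conformal symmetries. A neutral massive scalar was treated by LeFloch and Ma \cite{LM}, Wang \cite{Wang}, and Ionescu and Pausader \cite{IP}. A neutral massive spinor was treated by LeFloch, Ma and Zhang \cite{LMZ}.

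On a fixed flat background, Choquet-Bruhat and Christodoulou \cite{CBC} solved the conformally invariant Yang--Mills--Higgs--Dirac equations for small data. Massive fields with an abelian charge are studied in \cite{KWY,HIS}. Dong, LeFloch and Wyatt \cite{DLW} proved the stability of the $U(1)$ Higgs vacuum as a step towards the electroweak theory. We know of no earlier stability theorem for Minkowski spacetime with self-gravitating massive charged matter, even for $G=U(1)$.

Our starting point is the paper \cite{Dong}, where Dong obtained uniform energy bounds for the Klein--Gordon--Zakharov equations and asked whether other physical models have them. See \cite{DLY,Borges} for the Dirac--Klein--Gordon equations. He singled out the Einstein--Klein--Gordon equations as an unpromising case, because the metric perturbation decays only like $t^{-1}$. In wave coordinates the scalar field does acquire a logarithmic phase \cite{IP}. By \eqref{eq:scatter} this phase is absorbed by the proper time. By \eqref{eq:energy} the energies built from the corresponding boosts are bounded, up to any prescribed order.

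The proof has three parts.
\begin{enumerate}
\item In the proper time foliation the scale invariant curvature $s^2\Riem$ decays almost like $s^{-1}$. This leaves enough room that no null condition is needed. The foliation is that of Wang \cite{Wang}, the frame formulation goes back to Friedrich \cite{Fr1}, and the rescaling is the one used for the Milne model \cite{AM,FW}.
\item At top order we only prove a bound $s^{C_1}$, with $C_1$ independent of the order. Interpolation then makes a loss of derivatives almost free, and the massive fields can be integrated along rays as in \cite{Kl,LM}.
\item The unbroken Yang--Mills field is scale critical. It must be bounded with no loss, while our bounds on the derivatives of its source grow. We use Kirchhoff's formula in the radial gauge, following Eardley and Moncrief \cite{EM}, and split the current into a slow part and an oscillating part. The formula is applied in an exactly hyperbolic metric, chosen separately for each vertex.
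\end{enumerate}

\subsection{Reformulation of the equations}\label{sec:reform}

Let $\Lambda X=X\Phi_0$ for $X\in\mathfrak m$, and let $\pi$ be the orthogonal projection onto $\mathfrak g\Phi_0$. Since $P=D\varphi+W(\Phi_0+\varphi)$ and $\pi D\varphi=0$, the field $W$ is a smooth function of $(P,\varphi)$, linear in $P$, for small $\varphi$. Thus $\bD-D$ is algebraic in $V$. Put
\[
\widehat F_{\mu\nu}=(\bF_{\mu\nu})_\fh=F_{\mu\nu}+[W_\mu,W_\nu]_\fh .
\]
The tensor $T$ is a function of $(V,\widehat F)$ that vanishes to second order at the origin.

Let $Q$ denote any smooth equivariant function of $(V,\widehat F)$ that vanishes when $V=0$ and vanishes to second order at the origin. Write $Q_0$ if it depends only on $V$. Using $[\fh,\mathfrak m]\subset\mathfrak m$, the matter equations and the Bianchi identity for $\bF$ give
\begin{equation}\label{eq:first}
\begin{gathered}
D^\mu B_{\mu\nu}=\Lambda^*P_\nu+Q,\qquad D_{[\lambda}B_{\mu\nu]}=Q,\qquad D^\mu\widehat F_{\mu\nu}=Q_0,\qquad D_{[\lambda}\widehat F_{\mu\nu]}=Q_0,\\
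D^\mu P_\mu=U''\varphi+Q,\qquad D_\mu P_\nu-D_\nu P_\mu=\Lambda B_{\mu\nu}+Q,\qquad D_\mu\varphi=(1-\pi)P_\mu+Q,\\
i\gamma^\mu D_\mu\psi=Y(\Phi_0)\psi+Q,\qquad i\gamma^\mu D_\mu\Psi_\nu=Y(\Phi_0)\Psi_\nu+Q .
\end{gathered}
\end{equation}
The last equation comes from differentiating the Dirac equation. By the first Bianchi identity, spacetime curvature enters it only through $R_{\mu\nu}\gamma^\mu\psi$, which is of type $Q$ by the Einstein equations; compare \cite{Chen}.

We use three consequences of \eqref{eq:first}. First, in an orthonormal frame, the equations containing $D_0$ read
\begin{equation}\label{eq:sym}
D_0V+\alpha^iD_iV=\cM V+Q,\qquad D_0\widehat F+\alpha^iD_i\widehat F=Q_0 .
\end{equation}
The constant matrices $\alpha^i$ are symmetric and $\cM$ is skew, provided $\varphi$ is measured by $\langle U''\varphi,\varphi\rangle$. Indeed, $\cM$ couples $B_{0i}$ to $P_i$, couples $P_0$ to $\varphi$, and equals $-i\gamma^0Y(\Phi_0)$ on spinors. All these objects are equivariant under $H$ and under rotations of the frame.

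Second, differentiating once more gives
\begin{equation}\label{eq:KG}
(D^\mu D_\mu-M^2)V=DQ+Q+(F+\Riem)\cdot V,
\end{equation}
with constant coefficient contractions on the right. The matrix $M^2$ equals $\Lambda^*\Lambda$ on $B$, $\Lambda\Lambda^*+U''$ on $P$, $U''$ on $\varphi$, and $(y_0y_0^*,y_0^*y_0)$ on spinors. It is positive definite by (A1) and (A2).

Third, the current of the unbroken connection has the form
\begin{equation}\label{eq:current}
J_\nu:=D^\mu F_{\mu\nu}=Q_0+DQ_0 .
\end{equation}

\subsection{Some unsolved problems}

We do not treat massless fermions. We take the data as given; see \cite{AC,CD} for constructions of solutions to the constraints. Theorem \ref{thm:2} does not allow general tails at spatial infinity, which are available for a neutral scalar \cite{IP}. The bounds \eqref{eq:energy} lose derivatives, since $N$ is much larger than $n_0$. For charged components we expect logarithmic growth of $\mathcal E_1$, as the phase correction in \cite{HIS} suggests, but we only prove an upper bound.

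\subsection*{Outline}

Section \ref{sec:prelim} derives the rescaled equations. Section \ref{sec:YM} proves the pointwise estimate for Yang--Mills fields. Section \ref{sec:boot} contains the bootstrap argument and the proofs of the theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local existence}\label{sec:local}

For bosonic matter the local theory is classical \cite{CB}. Spinors need a comment, because $T$ contains $\bD\psi$; compare \cite{MN,LMZ}. In local coordinates, choose the orthonormal frame as a smooth function of $g_{\mu\nu}$, and set
\[
\Pi^\mu=\Box_gx^\mu,\qquad L=g^{\mu\nu}\del_\mu\bA_\nu,\qquad\zeta=(i\gamma^\mu\bD_\mu-Y)\psi .
\]
Reduce the Einstein and Yang--Mills equations as usual, by adding first derivatives of $\Pi$ and $L$. Replace the Dirac equation by $(i\gamma^\mu\bD_\mu+Y)\zeta=0$. Second derivatives of $g$ enter this equation through the scalar curvature and the divergence of the spin connection, hence only through $g^{\alpha\beta}\del_\alpha\del_\beta g$ and $\del\Pi$. Eliminate the former by the reduced Einstein equations and discard the latter. The result is a system of quasilinear wave equations with scalar principal part.

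By the Noether identities, the divergence of the Yang--Mills source is linear in $\zeta$. The divergence of $T$ is linear in $\del L$, $\zeta$, $\gamma^\mu\bD_\mu\zeta$ and $\del_\nu\Re\bar\psi\zeta$. We remove the last term by adding a constant multiple of $g_{\mu\nu}\Re\bar\psi\zeta$ to $T$ in the reduced system. Then $\Pi$ and $L$ solve wave equations and $\zeta$ solves a Dirac equation, with sources linear in $(\Pi,\del\Pi,L,\del L,\zeta)$. Their data vanish by the constraints, so they vanish.

This gives local existence, geometric uniqueness and finite speed of propagation. The lifespan on a unit ball depends on finitely many derivatives of the data. Hence a slice with uniformly bounded data has a development that contains a Gaussian neighbourhood of uniform width. The energy estimates below can be localized to domains of dependence, so the $H^N$ norms stay finite and continuous there. The solution therefore continues as long as these norms are bounded and the fields remain in the range of the bootstrap assumptions \eqref{eq:B1}--\eqref{eq:B2}.

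\subsection{Basic notations}

Put $\tau=\log s$, and write the Weingarten map of $\Sigma_s$ as $s^{-1}(1+\kappa)$. Write $h_s=\hz(\theta\cdot,\theta\cdot)$. To an $\hz$-orthonormal frame $E_i$ we associate the $g$-orthonormal frame
\[
e_0=\del_s,\qquad e_i=s^{-1}\theta^{-1}E_i .
\]
We take $\theta$ symmetric and positive at $s=1$, and propagate it so that the $e_i$ are parallel along $\del_s$. All fields then become $\tau$-dependent sections of tensor-spinor bundles over $\HH$.

Let $\nabla$ be the Levi-Civita connection of $\hz$ coupled to $A$. Sobolev norms are taken with $\nabla$, and $\nabla^{\le l}a$ denotes all derivatives of $a$ of order at most $l$. The corresponding connection of $h_s$ is
\[
\bar\nabla_i=(\theta^{-1})^a_i(\nabla_a+\Gamma_a),
\]
with $\Gamma$ an $\mathfrak{so}(3)$-valued one-form. If $b_j$ are the boost generators in the relevant representation, then
\[
\sD_i:=sD_{e_i}=\bar\nabla_i+(\delta_{ij}+\kappa_{ij})b_j .
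\]
The structure equations, with curvature components written schematically, are
\begin{equation}\label{eq:structure}
\del_\tau\theta=\kappa\theta,\qquad\del_\tau\kappa+\kappa+\kappa^2=s^2\Riem,\qquad\del_\tau\Gamma=\theta\cdot s^2\Riem .
\end{equation}
By the Gauss equation, the curvature of $h_s$ differs from constant curvature $-1$ by terms in $\kappa$, $\kappa^2$ and $s^2\Riem$.

Let $\mathsf E,\mathsf H$ be the electric and magnetic parts of the Weyl tensor. Let $T^\circ,k^\circ$ be the trace-free parts of $T_{ij},k_{ij}$. For our geodesic, hypersurface orthogonal congruence the Bianchi identities give \cite{EvE}
\begin{equation}\label{eq:Bianchi}
\begin{aligned}
\del_s(\mathsf E+\tfrac12T^\circ)-\operatorname{curl}\mathsf H+(\operatorname{tr}k)\mathsf E&=k^\circ\cdot\mathsf E+k\cdot T+\bar DT,\\
\del_s\mathsf H+\operatorname{curl}\mathsf E+(\operatorname{tr}k)\mathsf H&=k^\circ\cdot\mathsf H+k\cdot T+\bar DT .
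\end{aligned}
\end{equation}
The right-hand sides are schematic, and contain only tangential derivatives of $T$. The operator curl is formally self-adjoint on symmetric trace-free tensors.

\subsection{The rescaled equations and commutators}

Define
\[
v=s^{3/2}V,\quad f=s^2F,\quad u=(v,s^2\widehat F),\quad w=s^3(\mathsf E+\tfrac12T^\circ,\mathsf H),\quad K=s\kappa .
\]
The source in \eqref{eq:Bianchi} contains a derivative of $u$, while \eqref{eq:structure} gains no derivative. We therefore add the unknown
\[
\tu_l=(\sD_l-b_l)u=\bar\nabla_lu+\kappa_{lj}b_ju .
\]
Below, $\sC$ denotes constant equivariant matrices, and $\cM$ is extended by zero on $\widehat F$. The symbol $a*b$ denotes a bilinear expression whose coefficients are smooth equivariant functions of $(u,\kappa)$, with bounds uniform in $s\ge1$. For example,
\[
s^3T=u*u,\qquad s^3\Riem=\sC w+u*u,\qquad f=s^2\widehat F+s^{-1}v*v .
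\]

\begin{lemma}\label{lem:system}
With symmetric matrices $\alpha^i$ in each of the first three equations,
\begin{equation}\label{eq:system}
\begin{aligned}
D_\tau u+\alpha^i\bar\nabla_iu&=s\cM u+\sC u+(\kappa,u)*u,\\
D_\tau\tu+\alpha^i\bar\nabla_i\tu&=s\cM\tu+\sC\tu+\sC u+(\kappa,u)*\tu+(K,s^{-1}w,u)*u,\\
\del_\tau w+\alpha^i\bar\nabla_iw&=\kappa*w+u*(u,\tu),\\
\del_\tau K&=\sC w+\kappa*K+u*u,\\
\del_\tau\theta=s^{-1}K\theta,\qquad\del_\tau\Gamma&=s^{-1}\theta\cdot(\sC w+u*u).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Rescaling \eqref{eq:sym} gives
\[
D_\tau u+\alpha^i\sD_iu-cu=s\cM u+u*u,
\]
where $c=3/2$ on $v$ and $c=2$ on $\widehat F$. This is the first equation. Apply $\mathsf N_l=\sD_l-b_l$ to it, differentiating frame indices with $\bar\nabla$. We have
\begin{gather*}
[D_\tau,\mathsf N_l]=-\kappa_{lj}\sD_j+s^2\Riem_{0l}+f_{0l},\\
\mathsf N_l\sD_i-\sD_i\mathsf N_l=s^2\Riem_{li}+f_{li}+(\delta_{ij}+\kappa_{ij})[b_j,b_l].
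\end{gather*}
Since $\bar\nabla$ annihilates $\alpha^i$ and $\cM$, their commutators with $\mathsf N_l$ are linear in $\kappa$. In particular the mass term produces $K*u$. No derivative of $\kappa$ occurs, and the second equation follows.

The third equation is \eqref{eq:Bianchi}. The weight $s^3$ cancels the main part of $\operatorname{tr}k=s^{-1}(3+\operatorname{tr}\kappa)$, so there is no term $\sC w$. The remaining equations are \eqref{eq:structure}.
\end{proof}

\subsection{Sobolev--type inequalities}

\begin{lemma}\label{lem:sob}
For sections over $\HH$ and $0\le l\le n$, the following hold with constants independent of the connection.
\begin{itemize}
\item[(a)] $\|a\|_{L^\infty}\lesssim\|a\|_{H^2}$ and $\|a\|_{H^l}\lesssim\|a\|_{L^2}^{1-l/n}\|a\|_{H^n}^{l/n}$.
\item[(b)] $\|\,|\nabla^la|\,|\nabla^{n-l}b|\,\|_{L^2}\lesssim\|a\|_{L^\infty}\|b\|_{H^n}+\|b\|_{L^\infty}\|a\|_{H^n}$. If $c$ is smooth and equivariant and $|a|$ is small, then $\|c(a)-c(0)\|_{H^n}\lesssim\|a\|_{H^n}$.
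\item[(c)] The quantities $m_l=\|\omega\nabla^{\le l}a\|_{L^\infty}$ satisfy $m_l\lesssim m_0^{1-l/n}m_n^{l/n}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Kato's inequality and integration by parts. Part (b) follows from H\"older's inequality and
\[
\|\nabla^la\|_{L^{2n/l}}\lesssim\|a\|_{L^\infty}^{1-l/n}\|\nabla^na\|_{L^2}^{l/n}.
\]
The proof of this inequality in \cite[\S12]{Ham} uses only that the connection is metric. For (c), apply Landau's inequality to $\nabla^{l-1}a$ along unit geodesic segments, in a parallel frame. Since $\omega$ varies by a bounded factor on such segments, $m_l^2\lesssim m_{l-1}m_{l+1}$. Iteration gives the claim.
\end{proof}

\section{$L^\infty$--$L^\infty$ estimates for Yang--Mills fields}\label{sec:YM}

\subsection{Almost hyperbolic metrics}

\begin{lemma}\label{lem:hyp}
Let $h$ be a complete metric on $\mathbb R^3$. Suppose its curvature differs from constant curvature $-1$ by a tensor $\mathcal Z$ with $|\bar\nabla^{\le3}\mathcal Z|\le\mu$. Let $L\ge1$, with $\mu L$ sufficiently small. In geodesic polar coordinates $(r,\vartheta)$ about any point, put $h^\flat=dr^2+\sinh^2r\,d\vartheta^2$. Then
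\[
|(\nabla^\flat)^{\le2}(h-h^\flat)|\lesssim\mu L\qquad\text{for }r\le L .
\]
\end{lemma}

\begin{proof}
The coordinates are global by the Cartan--Hadamard theorem. Use a radially parallel orthonormal frame. Its coframe and its connection form are the boost and rotation parts of an $\mathfrak{so}(1,3)$-valued form $\mathcal A$ with curvature $\mathcal Z$. The corresponding form $\mathcal A^\flat$ for $h^\flat$ is flat. Both take the value $b_\vartheta=\vartheta^ib_i$ on $\del_r$. Hence, for an angular coordinate field $\del_B$, the difference $\mathcal D=(\mathcal A-\mathcal A^\flat)(\del_B)$ solves
\[
\del_r\mathcal D+[b_\vartheta,\mathcal D]=\mathcal Z(\del_r,\del_B),\qquad\mathcal D|_{r=0}=0 .
\]
The operator $\operatorname{ad}b_\vartheta$ is symmetric with eigenvalues $0,\pm1$, and the right-hand side is $O(\mu(e^r+|\mathcal D|))$. Gronwall's inequality gives the case $l=0$ of
\[
|\del_\vartheta^l\mathcal D|\lesssim\mu L\,e^{(l+1)r},\qquad l\le2 .
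\]
Assume this below order $l$. An angular derivative of the frame components of $\mathcal Z$ is a covariant derivative plus a connection term, each with a coefficient of size $e^r$. Thus $\del_\vartheta^i\mathcal Z=O(\mu e^{ir})$ for $i\le l$. The equation for $\del_\vartheta^l\mathcal D$ then has source $O(\mu Le^{(l+1)r}+\mu|\del^l_\vartheta\mathcal D|)$, and Duhamel's formula gives the bound at order $l$. Radial derivatives are read from the equation.

For $r\ge1$ the fields $\del_r$ and $e^{-r}\del_B$ have unit size and smoothly bounded connection coefficients, which proves the lemma there. For $r\le1$, use the same equation along the rays $t\mapsto tx$, with the Cartesian normal coordinate $x$ as the parameter.
\end{proof}

\subsection{The pointwise estimate}

In this subsection the metric is the exact product $-d\tau^2+h^\flat$, with $h^\flat$ hyperbolic, and $\nabla$ refers to $h^\flat$. Let $p=(\tau_p,x_p)$ with $\tau_p\ge1$, and let $r$ be the distance to $x_p$. Set $\mathcal B=\{r\le\tau_p\}$ and $\mathcal C=\{0\le\tau\le\tau_p-r\}$.

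\begin{proposition}\label{prop:YM}
Let $A$ be a smooth $H$-connection on $\mathcal C$, with curvature $F$ and current
\[
\cJ_\nu=D^\mu F_{\mu\nu},\qquad \cJ=\cJ_1+D_\tau\cJ_2+\cJ_3 .
\]
Let $\omega\ge1$ be a function on $\mathcal B$ with $|d\log\omega|\le5/6$, and assume $\omega(|F|+|\cJ|)\le a\le1$. Suppose a function $\mathcal G$ on $\mathcal B$ bounds, throughout $\mathcal C$,
\[
|\cJ_1|+|D_\tau\cJ_1|+|\nabla^{\le2}\cJ_2|+|D_\tau\cJ_2|+|\nabla^{\le1}\cJ_3|+\mathbf 1_{\tau\le1}(|F|+|D_\tau F|).
\]
Then
\begin{equation}\label{eq:YM}
|F(p)|\lesssim\int_{\mathcal B}\frac{\cosh r}{\sinh^2r}\,\big(\mathcal G+a^2\omega^{-2}\big)\,d\mathrm{vol}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We pass to flat space. Put $\rho=e^{\tau_p-\tau}$ and $z=\rho(-\cosh r,\vartheta\sinh r)$. The Minkowski metric in $z$ is $\rho^2(-d\tau^2+h^\flat)$. The lateral boundary of $\mathcal C$ becomes the light cone $z=p+\lambda\ell$, where $\ell=(-1,\vartheta)$. On it,
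\[
\rho=e^r,\qquad\lambda=\rho\sinh r,\qquad d\lambda=\rho^2dr,\qquad\ell=\rho^{-2}(\del_r-\del_\tau).
\]
By conformal covariance the flat current is $\rho^{-2}\cJ$. The Bianchi identity then gives, in the flat metric,
\begin{equation}\label{eq:waveF}
D^\lambda D_\lambda F=\rho^{-2}\big(D\wedge\cJ+2\,d\tau\wedge\cJ+O(|F|^2)\big).
\end{equation}
Norms are always taken in the product metric.

Let $I[\phi]=\iint\phi(p+\lambda\ell)\,\lambda\,d\lambda\,d\vartheta$. For a two-form $S$ and fixed Cartesian indices $\mu,\nu$,
\begin{equation}\label{eq:I}
I[\rho^{-2}S_{\mu\nu}]=\iint S(\Theta)\sinh r\,dr\,d\vartheta,\qquad\Theta=\rho\,\del_{z^\mu}\wedge\del_{z^\nu}.
\end{equation}
A boost of rapidity $r$ enlarges a bivector by at most a factor $Ce^r$. Hence $|\Theta|\lesssim e^r/\rho=1$ on the cone. The covariant derivatives of $\Theta$ obey the same bound, because the flat and product connections differ by a tensor that is parallel for the latter.

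\textbf{Step 2.} The image of $\mathcal C$ is star-shaped about $p$. With $x=z-p$, choose the gauge $x^\mu A_\mu=0$. Then
\[
A_\mu(z)=\int_0^1t\,x^\nu F_{\nu\mu}(p+tx)\,dt,\qquad\del^\mu A_\mu(z)=\int_0^1t^2x^\nu(\del^\mu F_{\nu\mu})(p+tx)\,dt .
\]
On the cone $A(\ell)=0$. Therefore only the angular part $A^\perp$ enters $[A^\mu,F_{\nu\mu}]\ell^\nu$ and $[A^\mu,[A_\mu,\cdot]]$. Changing variables along a generator gives
\[
|A^\perp|\lesssim\frac1{\sinh r}\int_0^r|F|\sinh r'\,dr',\qquad
\rho^2|\del^\mu A_\mu|\lesssim\frac1{\sinh^2r}\int_0^r\big(|\cJ|+|A^\perp||F|\big)\sinh^2r'\,dr' .
\]
Since $\omega(r')^{-1}\le e^{5(r-r')/6}\omega(r)^{-1}$, both quantities are $O(a\omega^{-1})$.

\textbf{Step 3.} Let $\chi(\tau)$ be smooth, vanish near $\tau=0$, and equal $1$ for $\tau\ge1$. Put $\phi=\chi F_{\mu\nu}$. Kirchhoff's formula reads $4\pi\phi(p)=-I[\Box\phi]$, and
\[
\Box\phi=D^\lambda D_\lambda\phi-2\del^\lambda[A_\lambda,\phi]+[\del^\lambda A_\lambda,\phi]-[A^\lambda,[A_\lambda,\phi]] .
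\]
The divergence term contributes nothing. Indeed, $X_\lambda=[A_\lambda,\phi]$ satisfies $x^\lambda X_\lambda=0$. Parametrize the cone by $\vec x\in\mathbb R^3$, and let $\vec X$ be the restriction of the spatial part of $X$. Differentiating $x^\lambda X_\lambda=0$ in $x^0$ gives
\[
|\vec x|^{-1}\del^\lambda X_\lambda=\operatorname{div}(\vec X/|\vec x|)
\]
on the cone, and the integral of this over $\mathbb R^3$ vanishes.

The last two terms in $\Box\phi$ and the quadratic term in \eqref{eq:waveF} are controlled by $a^2\omega^{-2}$, by Step 2. The terms containing derivatives of $\chi$, and the term $d\tau\wedge\cJ$, are controlled by $\mathcal G$. By \eqref{eq:I}, all of them are bounded by the right-hand side of \eqref{eq:YM}.

\textbf{Step 4.} It remains to estimate $\iint(D\wedge\chi\cJ)(\Theta)\sinh r\,dr\,d\vartheta$. The form $\chi\cJ$ has a decomposition with the same bounds as $\cJ$, so we drop $\chi$. We use two integrations by parts on the cone.

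First, $D_\tau=\nabla_r-(\nabla_r-D_\tau)$, and the operator in parentheses differentiates along a generator. If a coefficient $c$ and its derivative along the generators are bounded, then
\begin{equation}\label{eq:ibp1}
\iint c\cdot D_\tau\phi\,\sinh r\,dr\,d\vartheta=\iint c\cdot\nabla_r\phi\,\sinh r\,dr\,d\vartheta+O\Big(\iint|\phi|\cosh r\,dr\,d\vartheta\Big).
\end{equation}
Second, view the restriction of $\phi$ to the cone as a section over $\mathcal B$. Its covariant derivative is $\nabla\phi-dr\otimes D_\tau\phi$, and the gauge potential involved is $A^\perp=O(1)$. If $c$ and its derivatives are bounded, integration by parts on $\mathcal B$ gives
\begin{equation}\label{eq:ibp2}
\Big|\iint c\cdot\nabla\phi\,\sinh r\,dr\,d\vartheta\Big|\lesssim\iint\big(|\phi|+|D_\tau\phi|\big)\cosh r\,dr\,d\vartheta .
\end{equation}
There are no boundary terms, because of the cutoff and the factor $\sinh r$.

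The terms $D_\tau\cJ_1$ and $\nabla\cJ_3$ are bounded directly. Apply \eqref{eq:ibp2} to $\nabla\cJ_1$, and \eqref{eq:ibp1} to $D_\tau\cJ_3$. Next write $\nabla D_\tau\cJ_2=D_\tau\nabla\cJ_2+O(|F||\cJ_2|)$ and apply \eqref{eq:ibp1}. Finally, \eqref{eq:ibp1} reduces $D_\tau^2\cJ_2$ to $|D_\tau\cJ_2|$ and $\nabla_rD_\tau\cJ_2$. The latter is treated as before, since $\del_r$ is parallel along the generators. Every resulting term is $O(\iint\mathcal G\cosh r\,dr\,d\vartheta)$, which proves \eqref{eq:YM}.
\end{proof}

\section{Bootstrap argument}\label{sec:boot}

\subsection{The bootstrap assumptions}

Put $n_1=n_0+10$. We choose a small $\delta>0$, then $N$, then a large $C_*$, and finally $\eps_0$. In exponents, $C$ depends only on $n_0$, and $\delta$ is so small that every $C\delta$ below is less than $\min(\delta_0,1/100)$. Implicit constants may depend on $N$ and $\delta$, but not on $C_*$. Set $\eps_1=C_*\eps$, with $\eps_1^2\le\eps$. Assume that on $1\le s<s_1$
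\begin{align}
\omega|u|+|\nabla^{\le1}(\theta-1)|+|\Gamma|&\le\eps_1,\label{eq:B1}\\
\omega|\nabla^{\le1}(u,\tu)|+|\nabla^{\le1}(w,K)|&\le\eps_1s^{1/10}.\label{eq:B2}
\end{align}
By \eqref{eq:data} and the Gauss--Codazzi equations, the $H^N$ norms of $\omega u,\omega\tu,w,K,\theta-1,\Gamma$ are $O(\eps)$ at $s=1$. The assumptions therefore hold for $s_1$ close to $1$.

\subsection{Energy estimates at top order}

\begin{proposition}\label{prop:top}
There is a constant $C_1$, independent of $N$, such that
\[
\|(\omega u,\omega\tu,w,K,\theta-1,\Gamma)\|_{H^N}\lesssim\eps s^{C_1}.
\]
\end{proposition}

\begin{proof}
Use the norm $\|a\|_\star=\sum_{l\le N}\lambda^l\|\nabla^la\|_{L^2}$, with $\lambda=\lambda(N)$ small. Set
\[
X=\|\omega u\|_\star,\qquad Y=\|\omega\tu\|_\star+\|w\|_\star+\|K\|_\star,\qquad Z=\|\theta-1\|_\star+\|\Gamma\|_\star .
\]
Multiply the first two equations in \eqref{eq:system} by $\omega$. Apply $\nabla^l$ to each equation and pair it with $\nabla^l$ of its unknown $a$. The matrix $s\cM$ is skew and commutes with $\nabla$, so it does not contribute. Four kinds of terms remain.

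\emph{Linear terms.} These come from $\sC$, from $d\log\omega$, and from the curvature of $\hz$. The curvature appears only in $[\nabla^l,\nabla_a]$, which has order $l-1$. Hence the terms of order $l$ have coefficients bounded independently of $l$. The terms of lower order are absorbed by taking $\lambda$ small.

\emph{The coefficients $\theta^{-1}$ and $\Gamma$ of $\bar\nabla$.} Integration by parts and Lemma \ref{lem:sob}(b) bound their contribution by
\[
C_N\big(\eps_1\|a\|_\star+\|\nabla^{\le1}a\|_{L^\infty}Z\big).
\]

\emph{Gauge curvature.} The commutators $[D_\tau,\nabla]$ and $[\nabla,\nabla]$ contain $f$, multiplied by factors of $\theta$. They contribute
\[
C_N\big(\eps_1\|a\|_\star+\|a\|_{L^\infty}(X+Z)\big).
\]

\emph{Products.} We use Lemma \ref{lem:sob}(b), placing the weight $\omega$ on a factor $u$ or $\tu$. Suppose that $\tu$, $w$ or $K$ carries the highest derivatives. In \eqref{eq:system}, either the other factor is $u$ or the product contains $s^{-1}$, possibly through $\kappa=s^{-1}K$. Its coefficient is therefore $O(\eps_1)$, with no growth. The factor $s^{1/10}$ from \eqref{eq:B2} occurs without a compensating $s^{-1}$ only in front of $X$ or $Z$. In the equation for $u$ it occurs only in front of $Z$.

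Altogether, with $C_0$ independent of $N$,
\begin{align*}
\del_\tau X&\le(C_0+C_N\eps_1)X+C_N\big(s^{-1}Y+s^{1/10}Z\big),\\
\del_\tau Y&\le(C_0+C_N\eps_1)Y+C_Ns^{1/10}(X+Z),\\
\del_\tau Z&\le C_N\big(s^{-1}(X+Y)+s^{-9/10}Z\big).
\end{align*}
Take $C_N\eps_1\le1/2$. Then $\mathcal X=X+s^{-1/4}Y+s^{1/4}Z$ satisfies
\[
\del_\tau\mathcal X\le\big(C_0+1+C_Ns^{-3/20}\big)\mathcal X .
\]
Gronwall's inequality proves the claim with $C_1=C_0+2$.
\end{proof}

\subsection{Decay of the geometry and of the massive fields}

Choose $N$ so that $C_1n_1/(N-2)\le\delta$, and put $\eps_2=C_*^{1-n_1/(N-2)}\eps$. The ratio $\eps_2/\eps_1$ is as small as we wish if $C_*$ is large.

\begin{lemma}\label{lem:geom}
We have
\[
\omega|\nabla^{\le n_1}u|\lesssim\eps_2s^\delta,\qquad\|(w,K)\|_{H^{n_1}}\lesssim\eps s^{C\delta},\qquad\|(\theta-1,\Gamma)\|_{H^{n_1}}\lesssim\eps .
\]
\end{lemma}

\begin{proof}
Proposition \ref{prop:top} and Lemma \ref{lem:sob}(a) give $\omega|\nabla^{\le N-2}u|\lesssim\eps s^{C_1}$. Interpolating with \eqref{eq:B1} by Lemma \ref{lem:sob}(c) proves the first bound.

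In the equation for $w$, the operator $\alpha^i\bar\nabla_i$ is skew for the volume form of $h_s$. The logarithmic $\tau$-derivative of this volume form is $\operatorname{tr}\kappa$. Since $\omega^{-2}\in L^2(\HH)$, the $L^2$ norm for $h_s$ satisfies
\[
\del_\tau\|w\|_{L^2}\lesssim\eps_1s^{-9/10}\|w\|_{L^2}+\eps_1^2s^\delta .
\]
Thus $\|w\|_{L^2}\lesssim\eps s^\delta$. Interpolation with Proposition \ref{prop:top} gives $\|w\|_{H^{n_1}}\lesssim\eps s^{2\delta}$. The equation for $K$ now yields
\[
\del_\tau\|K\|_{H^{n_1}}\lesssim\eps s^{C\delta}+\eps_1s^{-9/10}\|K\|_{H^{n_1}},
\]
which gives the bound for $K$. The equations for $\theta$ and $\Gamma$ are linear, with coefficients of size $\eps s^{-1+C\delta}$ in $H^{n_1}$. These are integrable in $\tau$, and the last bound follows.
\end{proof}

Let $\xi=(v,M^{-1}D_sv)$, and let $\mathbb J$ be the skew matrix $\left(\begin{smallmatrix}0&M\\-M&0\end{smallmatrix}\right)$.

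\begin{lemma}\label{lem:ODE}
We have $D_s\xi=\mathbb J\xi+\cR$, where for $l\le n_0+2$
\begin{equation}\label{eq:R}
|\nabla^l\cR|\lesssim s^{-3/2+C\delta}|\nabla^{\le l+2}v| .
\end{equation}
Consequently $\omega|\xi|\lesssim\eps_2$.
\end{lemma}

\begin{proof}
In the geodesic foliation,
\[
D^\mu D_\mu=-D_s^2-s^{-1}(3+\operatorname{tr}\kappa)D_s+s^{-2}\sD_i\sD_i .
\]
Hence \eqref{eq:KG} becomes\begin{align*}
D_s^2v+M^2v={}&s^{-2}\big(\sD_i\sD_i+\tfrac34+\tfrac32\operatorname{tr}\kappa\big)v-s^{-1}(\operatorname{tr}\kappa)D_sv\\
&-s^{3/2}\big(DQ+Q+(F+\Riem)\cdot V\big).
\end{align*}
Eliminate $D_sV$ and $D_s\widehat F$ by \eqref{eq:sym}. Each term on the right then contains a factor $\nabla^{\le2}v$. By Lemma \ref{lem:geom} its coefficient, together with its derivatives, is $O(s^{-3/2+C\delta})$. This proves \eqref{eq:R}.

The connection $D$ preserves norms, so $\del_s|\xi|\le|\cR|\lesssim\eps_2s^{-5/4}\omega^{-1}$. Integration in $s$ finishes the proof.
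\end{proof}

\subsection{Decay of the Yang--Mills field}

\begin{proposition}\label{prop:f}
We have $\omega|f|\lesssim\eps$.
\end{proposition}

\begin{proof}
For $\tau\le1$ this follows from Proposition \ref{prop:top}. Fix $p=(\tau_p,x_p)$ with $\tau_p\ge1$, and put $s_p=e^{\tau_p}$. In the metric $s^{-2}g=-d\tau^2+h_s$, the curvature $F$ has frame components $f$. Its current $\cJ^g$ has frame components $s^3J$.

\textbf{Step 1.} We decompose the current. Write $\mathcal O(s^{-b})$ for a quantity bounded, together with its first two $\nabla$-derivatives, by $\eps_1^2s^{-b+C\delta}\omega^{-2}$. In \eqref{eq:current}, tangential derivatives gain $s^{-1}$ and cubic terms gain $s^{-3/2}$. Hence
\[
\cJ^g=q(\xi,\xi)+\mathcal O(s^{-1})
\]
for a constant equivariant bilinear map $q$. On the finite dimensional space of such maps, the operator
\[
q\mapsto\dot q=q(\mathbb J\cdot,\cdot)+q(\cdot,\mathbb J\cdot)
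\]
is skew. The space is therefore the sum of its kernel and its range, and $q=q_1+\dot q_2$ with $\dot q_1=0$. Set
\[
\cJ_1=q_1(\xi,\xi),\qquad\cJ_2=s^{-1}q_2(\xi,\xi).
\]
Lemma \ref{lem:ODE} gives
\begin{equation}\label{eq:split}
\begin{gathered}
\cJ^g=\cJ_1+D_\tau\cJ_2+\mathcal O(s^{-1}),\qquad D_\tau\cJ_1=\mathcal O(s^{-1/2}),\qquad\cJ_2=\mathcal O(s^{-1}),\\
|\cJ_1|+|D_\tau\cJ_2|\lesssim\eps_1^2\omega^{-2}.
\end{gathered}
\end{equation}
The last bound has no loss in $s$. We regard $\cJ_1,\cJ_2$ as one-forms through the coframe $(d\tau,\theta)$. Since $\del_\tau\theta=\kappa\theta$, the bounds \eqref{eq:split} still hold when $D_\tau$ is the derivative of a static product metric.

\textbf{Step 2.} We choose the hyperbolic metric. By the Gauss equation and Lemma \ref{lem:geom}, Lemma \ref{lem:hyp} applies to $h_{s_p}$ with center $x_p$, with $L=\tau_p$, and with $\mu\lesssim\eps s_p^{-1+C\delta}$. It gives a hyperbolic metric $h^\flat$ on the ball $\mathcal B$ of radius $\tau_p$, with
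\[
|\nabla^{\le2}(h_{s_p}-h^\flat)|\lesssim\eps s_p^{-9/10}.
\]
Thus $h^\flat$ is $O(\eps)$-close to $\hz$ in $C^2$, and $|d\log\omega|\le5/6$ in $h^\flat$.

Define two functions on $\HH$ by
\[
G_0=\sup_{\tau\le1}\omega\big(|f|+|D_\tau f|\big),\qquad G_1=\sup_\tau s^{1/2}|\nabla^{\le2}\kappa| .
\]
Bound each supremum by its initial value plus the integral of the time derivative, and use the equations. Proposition \ref{prop:top} and Lemma \ref{lem:geom} then give $\|(G_0,G_1)\|_{L^2\cap L^\infty}\lesssim\eps$. Integrating $\del_\tau\theta=\kappa\theta$ from $\tau$ to $\tau_p$ gives
\[
|\nabla^{\le2}(h_s-h^\flat)|+|\nabla^{\le2}\kappa|\lesssim s^{-1/2}G_1+\eps s_p^{-9/10}\qquad\text{on }[0,\tau_p]\times\mathcal B .
\]
Let $\cJ$ be the current of $F$ for $-d\tau^2+h^\flat$. The terms containing $D_\tau F$ are the same in $\cJ$ and $\cJ^g$. So $\cJ-\cJ^g$ consists of terms $(h_s-h^\flat)\nabla F$, $\nabla(h_s-h^\flat)F$ and $\kappa F$, and
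\[
|\nabla^{\le1}(\cJ-\cJ^g)|\lesssim\omega^{-1}\big(G_1+\eps s_p^{-3/4}\big).
\]
Put this difference, and the remainder in \eqref{eq:split}, into $\cJ_3$. Proposition \ref{prop:YM} applies with $a\lesssim\eps_1$ and gives
\begin{equation}\label{eq:fG}
|f(p)|\lesssim\int_{\mathcal B}\frac{\cosh r}{\sinh^2r}\,\omega^{-1}G_2\,d\mathrm{vol},\qquad G_2=\eps\omega^{-1}+G_0+G_1+\eps s_p^{-3/4}.
\end{equation}
We have $\omega^{-1}\in L^3(\HH)$, and $\mathcal B$ has volume $O(s_p^2)$. Hence $\|G_2\|_{L^3\cap L^\infty(\mathcal B)}\lesssim\eps$.

\textbf{Step 3.} The region $r\le1$ contributes $O(\eps\omega(x_p)^{-1})$ to \eqref{eq:fG}. Elsewhere use $r\ge\frac9{10}d(x_p,\cdot)$, where $d$ is the distance of $\hz$. By H\"older's inequality, it suffices to prove
\[
\int_{\HH}\big(\cosh d(x_p,x)\big)^{-27/20}\big(\cosh d(o,x)\big)^{-9/8}dx\lesssim(\cosh d_0)^{-9/8},\qquad d_0=d(o,x_p).
\]
Use Fermi coordinates $(t,\sigma,\beta)$ about a geodesic through $o$ and $x_p$. Then
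\[
\cosh d(o,x)=\cosh\sigma\cosh t,\qquad\cosh d(x_p,x)=\cosh\sigma\cosh(t-d_0),
\]
and $dx=\cosh\sigma\sinh\sigma\,d\sigma\,dt\,d\beta$. The integral factors. The $\sigma$ integral converges because $\frac{27}{20}+\frac98>2$. The $t$ integral is $O(e^{-9d_0/8})$ because $\frac{27}{20}>\frac98$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:1}]
\textbf{Step 1.} Lemmas \ref{lem:geom} and \ref{lem:ODE} and Proposition \ref{prop:f} bound the left-hand sides of \eqref{eq:B1} and \eqref{eq:B2} by constant multiples of $\eps_2$ and $\eps_2s^{C\delta}$. For large $C_*$ this improves both assumptions by a factor $1/2$. By Proposition \ref{prop:top} and Section \ref{sec:local}, the solution exists for all $s\ge1$.

The first three bounds in \eqref{eq:decay} are now proved. The equation for $\theta$ shows that $h_s$ converges in $C^2$, at the stated rate, to a complete metric $h_\infty$. This metric is hyperbolic by the Gauss equation.

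\textbf{Step 2.} The metrics $h_s$ are uniformly equivalent to $\hz$. So $\Sigma_1$ is a Cauchy surface, and $s\to\infty$ along every future inextendible causal geodesic. Along such a geodesic $\ddot s=-k(\dot\gamma^\top,\dot\gamma^\top)\le0$, since $k$ is positive. Thus $s$ grows at most linearly in the affine parameter, and the geodesic is complete.

\textbf{Step 3.} By \eqref{eq:R}, Lemma \ref{lem:sob}(a) and Proposition \ref{prop:top},
\[
\del_s\|\xi\|_{L^2}\lesssim s^{-3/2+C\delta}\|v\|_{H^2}\lesssim s^{-5/4}\big(\|\xi\|_{L^2}+\eps\big).
\]
Hence $\|\xi\|_{L^2}\lesssim\eps$, and interpolation gives $\|v\|_{H^{n_0+2}}\lesssim\eps s^\delta$. The neutral projection commutes with $\mathbb J$, and on neutral fields $\nabla$ commutes with $\del_s$. Therefore
\[
\del_s\|\xi_{\rm neu}\|_{H^{n_0}}\le\|\cR\|_{H^{n_0}}\lesssim\eps s^{-5/4}.
\]
By Lemma \ref{lem:geom}, $\mathcal E_n(s,V)$ is comparable to $\|v\|_{H^n}^2$ for $n\le n_0$, and likewise for $V_{\rm neu}$. This proves \eqref{eq:energy}.

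Finally, in the gauge $A(\del_s)=0$ we have $\del_s(e^{-s\mathbb J}\xi)=O(\eps s^{-3/2+C\delta})$. Integrating to infinity proves \eqref{eq:scatter}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Put $r=|x|$, and let $\eta$ be the Minkowski metric. In outgoing Kerr--Schild coordinates the Kerr--Newman solution has the form
\[
g=\eta+O(\eps r^{-1})\,\mathsf l\otimes\mathsf l,\qquad\bA=O(\eps r^{-1})\,\mathsf l .
\]
Here $\mathsf l$ is the sum of $d(r-t)$, an angular one-form of size $O(r^{-1})$, and $O(r^{-2})dr$. All coefficients are time-independent symbols.

By Section \ref{sec:local}, the solution exists for $0\le t\le1$ and is $O(\eps)$-close to the vacuum. By finite speed of propagation it is Kerr--Newman where $r\ge t+0.55$. We use Kerr--Schild coordinates there, and extend it by the Kerr--Newman solution to the whole region $\{t\ge0,\ r\ge t+0.55\}$.

Let $\Sigma=\{t=\sqrt{1+r^2}-1\}$. Its part $r\ge1$ lies in that region. In a Minkowski orthonormal frame adapted to $\Sigma$, the form $d(r-t)$ has size $r^{-1}$ and $dr$ has size $r$. Hence $\mathsf l=O(r^{-1})$. The same bounds hold after differentiating along the frame, which acts on symbols like $r\del_r$. For $r\ge1$ we thus have, with all derivatives,
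\[
h-\hz=O(\eps r^{-3}),\qquad k-h=O(\eps r^{-3}),\qquad F=O(\eps r^{-2}),\qquad V=0 .
\]
Since $\omega\sim r^{3/4}$ and the volume element is comparable to $r\,dr\,d\vartheta$, condition \eqref{eq:data} holds with a constant multiple of $\eps$. Theorem \ref{thm:1} gives the solution to the future of $\Sigma$.

A future causal geodesic that reaches $\Sigma$ is complete by Theorem \ref{thm:1}. One that does not reach $\Sigma$ eventually stays in the Kerr--Newman region. There the conserved quantity $-g(\del_t,\dot\gamma)$ is comparable to $\dot t$, so this geodesic is complete as well.
\end{proof}

\end{document}
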